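\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[Thm]{Definition}
\newtheorem{remark}[Thm]{Remark}
\renewcommand\theenumi{(\alph{enumi})}
\renewcommand\labelenumi{\textup{\theenumi}}
\renewcommand{\qedsymbol}{\ensuremath{\blacksquare}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cay}{\mathsf{Cay}}
\newcommand{\rad}{\mathsf{Rad}}
\newcommand{\sym}{\mathsf{Sym}}
\newcommand{\CI}{CI${}^{(2)}$}
\newcommand{\sg}[1]{\langle #1\rangle}
\newcommand{\hgt}{\operatorname{ht}}

\title{The threshold for the Cayley isomorphism property of $\Z_p^n$}
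\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for almost all primes $p$, the largest $n$ for which $\Z_p^n$ is a CI-group has order of magnitude $(\log p)^{1/3}$. The upper bound holds for every prime. The answer is the same for graphs, digraphs and binary relational structures.
\end{abstract}

\section{Introduction}\label{intro}

Given a finite group $H$ and a subset $S\subseteq H$, the \textit{Cayley digraph} $\cay(H,S)$ has vertex set $H$ and an arc from $g$ to $sg$ for all $g\in H$, $s\in S$. It is an undirected graph when $S=S^{-1}$. A tuple $\fS=(S_1,\dots,S_m)$ of subsets defines a \textit{colored Cayley digraph} $\cay(H,\fS)$, and isomorphisms of colored digraphs are required to preserve each color. One calls $H$ a \textit{\CI-group} if, whenever $\cay(H,\fS)$ and $\cay(H,\fS')$ are isomorphic, some automorphism of $H$ maps $\fS$ to $\fS'$. Asking this only for digraphs defines \textit{DCI-groups}, and asking it only for undirected graphs defines \textit{CI-groups}. Thus \CI\ implies DCI, which implies CI.

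The problem of classifying these groups grew out of a conjecture of \'Ad\'am \cite{adam}, and the cyclic case was settled by Muzychuk \cite{M95,M97}. The CI and DCI properties pass to subgroups, and Babai and Frankl \cite{BF} showed that, with a few small exceptions, the Sylow subgroups of a CI-group are elementary abelian. They asked whether all groups $\Z_p^n$ have the property. These groups remain at the center of the classification: every DCI-group of odd order is a direct product of elementary abelian groups \cite{palfy}. Products of such groups of small rank were treated by Kov\'acs and Muzychuk \cite{KM} ($\Z_p^2\times\Z_q$), by Muzychuk and Somlai \cite{MS} ($\Z_p^3\times\Z_q$), and by Kov\'acs and Ryabov \cite{KR} ($\Z_p^4\times\Z_q$).

Let $r(p)$ be the largest $n$ such that $\Z_p^n$ is a DCI-group. Hirasaka and Muzychuk \cite{HM} proved that $r(p)\ge4$, and Feng and Kov\'acs \cite{FK} that $r(p)\geq5$. An example of Nowitz \cite{nowitz} shows that $r(2)=5$. Muzychuk \cite{M03} proved that $r(p)$ is always finite. Counterexamples were then found in rank $4p-2$ by Spiga \cite{spiga} and in rank $2p+3$ by Somlai \cite{S11}; a modification of rank $2p+2$ is reported in \cite{palfy}. Undirected counterexamples exist for every prime \cite{nowitz,S11,MM}. P\'alfy \cite[Problem 1]{palfy} lists the determination of $r(p)$, and of its growth with $p$, as one of the three most important open problems on DCI-groups.

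We determine the order of magnitude of $r(p)$ for almost all primes.

\begin{Thm}\label{main}
There are absolute constants $c,C>0$ with the following properties.
\begin{enumerate}
\item For every prime $p$ we have $r(p)\le C(\log p)^{1/3}$.
\item For all $0<\varepsilon<1$ and $x\ge2$, the inequality $r(p)\ge c(\varepsilon\log p)^{1/3}$ holds for all but at most $x^\varepsilon$ primes $p\le x$.
\item For every odd prime $p$ we have $r(p)\ge c(\log\log p)^{1/3}$.
\end{enumerate}
Moreover, the number of primes $p$ for which $\Z_p^n$ is not a DCI-group is $2^{\Theta(n^3)}$ as $n\to\infty$. All of this remains true with CI or \CI\ in place of DCI.
\end{Thm}

The exceptional set in (b) cannot be omitted unless there are only finitely many Mersenne primes, since $r(p)=O(\log\log p)$ for those (Remark \ref{mersenne}).

Theorem \ref{main} is deduced from an arithmetic criterion. We write $\sg{\cdot,\cdot}$ for the standard scalar product.

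\begin{de}\label{obs}
A \textit{$p$-obstruction of dimension $n$} consists of two finite families $(x_i,\lambda_i)_{i\in I}$ and $(\xi_j,w_j)_{j\in J}$ of pairs of vectors from $\Z^n$ such that
\begin{align}
&\textstyle\sum_i x_i\otimes\lambda_i\equiv0\quad\text{and}\quad\sum_j\xi_j\otimes w_j\equiv0\pmod p,\tag{O1}\label{O1}\\
&\sg{\xi_j,x_i}\sg{\lambda_i,w_j}\equiv0\pmod p\quad\text{for all }i\in I,\ j\in J,\tag{O2}\label{O2}\\
&\textstyle\sum_{i,j}\sg{\xi_j,x_i}^p\sg{\lambda_i,w_j}\not\equiv0\pmod{p^2}.\tag{O3}\label{O3}
\end{align}
The least dimension of a $p$-obstruction is denoted by $\nu(p)$.
\end{de}

\begin{Thm}\label{criterion}
Let $n\geq1$ and let $p>64^{n^2}$ be a prime.
\begin{enumerate}
\item If $\nu(p)>n$, then $\Z_p^n$ is a \CI-group.
\item If $\nu(p)\le n$, then $\Z_p^{2n+1}$ is not a CI-group.
\end{enumerate}
\end{Thm}

We shall see that $\nu(p)=O((\log p)^{1/3})$. Hence
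\begin{equation}\label{factor2}
\nu(p)-1\le r(p)\le2\nu(p)
\end{equation}
for \textit{every} sufficiently large prime. We have not optimized the constants, and the results say nothing new about small cases such as $\Z_3^6$.

The paper is arranged as follows. Section \ref{sec1} recalls what we need about Schur rings and shows that isomorphisms may be assumed to commute with scalars. In Section \ref{sec2} we prove that, modulo radicals of basic sets, they have small degree on every line. Section \ref{sec3} relates maps of this kind to obstructions. Theorem \ref{criterion} is proved in Section \ref{sec4} and Theorem \ref{main} in Section \ref{sec5}.

\section{Schur rings}\label{sec1}

From now on $V=\F_p^n$ is written additively and maps act on the left. The translation by $v$ is denoted by $\tau_v$, and $\hat V$ is the group of all translations. For a map $h$ between abelian groups put $\Delta_xh(u)=h(u+x)-h(u)$. We write $\deg h<e$ if all $e$-fold differences of $h$ vanish; in particular, $\deg h<0$ means $h=0$. For maps between $\F_p$-spaces this is the total degree of the \textit{reduced} polynomial representing $h$, the one in which all exponents are less than $p$. Such a map is called \textit{homogeneous} if $h(tu)=th(u)$ for all $t\in\F_p$.

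\subsection{Transitivity modules}

Let $\hat V\le G\le\sym(V)$. The orbits of the stabilizer $G_0$ are the \textit{basic sets} of a Schur ring $\fA$, the \textit{transitivity module} of $G$. We denote by $T(x)$ the basic set containing $x$. The orbitals of $G$ are the arc sets of the digraphs $\cay(V,T(x))$, so
\begin{equation}\label{diff}
g(u+x)-g(u)\in T(x)\qquad(g\in G,\ u,x\in V).
\end{equation}
An \textit{$\fA$-subgroup} is a subspace which is a union of basic sets. Its cosets form a block system of $G$. The \textit{radical} of a set $T$ is $\rad(T)=\{v\in V\mid T+v=T\}$. The next lemma is classical \cite[\S23]{W64}.

\begin{lem}\label{schur}
Let $T$ be a basic set. Then $\sg T$ and $\rad(T)$ are $\fA$-subgroups, and $tT$ is a basic set for every $t\in\F_p^*$.
\end{lem}

If $L\le U$ are $\fA$-subgroups, then the setwise stabilizer of $U$ induces on $U/L$ a group containing the translations. Its basic sets are the images of the basic sets contained in $U$. In particular, the image of $T$ in the section $\sg T/\rad(T)$ is a basic set which spans this section and has trivial radical.

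\subsection{Homogeneous isomorphisms}

The passage to a Sylow subgroup in the following statement is the usual one, going back to Babai \cite{babai}.

\begin{prop}\label{homog}
Suppose that $\cay(V,\fS')$ and $\cay(V,\fS)$ are isomorphic. Then there are a homogeneous isomorphism $f\colon\cay(V,\fS')\to\cay(V,\fS)$ and a $p$-group $G$ of automorphisms of $\cay(V,\fS)$ which contains $\hat V$ and $f\hat Vf^{-1}$.
\end{prop}

\begin{proof}
Let $G\geq\hat V$ be a Sylow $p$-subgroup of the automorphism group of $\cay(V,\fS)$. The $2$-closure of a $p$-group is a $p$-group \cite{W69}, so $G$ contains every permutation which fixes all its orbitals. Take any isomorphism $f$. After composing it with an automorphism we have $f\hat Vf^{-1}\le G$, and after composing it with a translation also $f(0)=0$.

Let $\sigma_t$ be multiplication by $t\in\F_p^*$, and put $\sigma_t'=f\sigma_tf^{-1}$. By Lemma \ref{schur}, $\sigma_t$ permutes the orbitals of $G$. Let $q<p$ be a prime. In the integral group ring of $V$, the $q$-th power of the sum of a set $T$ is congruent modulo $q$ to the sum of $qT$. Hence for every translation invariant relation $R$, the relation $\sigma_q(R)$ consists of the pairs joined by a number of $R$-walks of length $q$ which is not divisible by $q$. If $R$ is an orbital of $G$, this applies both to $R$ and to $f^{-1}(R)$. The description is preserved by $f$, so $\sigma_q'(R)=\sigma_q(R)$.

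The primes $q<p$ generate $\F_p^*$. Thus, for a primitive root $t$, the maps $\sigma=\sigma_t$ and $\sigma'=\sigma_t'$ permute the orbitals in the same way. Therefore they normalize $G_0$, and $\sigma'\in G_0\sigma$. Now $\sg\sigma$ and $\sg{\sigma'}$ are complements to the normal $p$-subgroup $G_0$ in $G_0\sg\sigma$. By the Schur--Zassenhaus theorem there is $g\in G_0$ with $g\sigma'g^{-1}\in\sg\sigma\cap G_0\sigma=\{\sigma\}$. The isomorphism $gf$ has the required properties.
\end{proof}

\section{Basic sets with trivial radical}\label{sec2}

In this section $p>4^{n^2}$ and $G$ is a $p$-group with $\hat V\le G\le\sym(V)$. A central element of $G$ commutes with $\hat V$ and is therefore a translation. Applying this remark to successive quotients we find a basis $e_1,\dots,e_n$ such that each $V_i=\sg{e_1,\dots,e_i}$ is an $\fA$-subgroup and $\tau_{e_i}$ is central modulo $K_{i-1}$. Here $K_i$ denotes the kernel of $G$ on $V/V_i$, so that $K_0=1$ and $K_n=G$.

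\begin{lem}\label{poly}
Suppose that $|G|\le p^{4^n}$. For all $g_1,\dots,g_k\in G$ and $v\in V$, the map $\Z^k\to V$, $t\mapsto g_1^{t_1}\cdots g_k^{t_k}(v)$, is given by polynomials over $\F_p$ of total degree at most $4^{n^2}$.
\end{lem}

\begin{proof}
The nilpotency class of $G$ is at most $l=4^n$. Let $\gamma_j(G)$ be the terms of the lower central series. The derivatives of a map $\phi\colon\Z^k\to G$ are the maps $t\mapsto\phi(t+s)\phi(t)^{-1}$. For an integer $D\geq1$, let $\mathcal P_D$ be the set of maps whose $j$-fold derivatives take values in $\gamma_{\lceil j/D\rceil}(G)$ for all $j\ge1$. The Lazard--Leibman theorem (\cite{leibman}, \cite[Proposition 6.2]{GT}), applied to the filtration $(\gamma_{\lceil j/D\rceil}(G))_j$, states that $\mathcal P_D$ is a group under pointwise multiplication.

The setwise stabilizer $G^{(i)}$ of $V_i$ acts on $V_i/V_{i-1}$ by translations. This gives a homomorphism $\chi_i\colon G^{(i)}\to\F_p$ with kernel $G^{(i-1)}$ and $\chi_i(\tau_{e_i})=1$. Define maps $\phi_i\colon\Z^k\to G^{(i)}$ by
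\[
\phi_n(t)=g_1^{t_1}\cdots g_k^{t_k}\tau_v,\qquad a_i=\chi_i\circ\phi_i,\qquad\phi_{i-1}(t)=\tau_{-a_i(t)e_i}\phi_i(t).
\]
Then $\phi_n\in\mathcal P_1$. If $\phi_i\in\mathcal P_D$, then $\deg a_i\le lD$, and both factors of $\phi_{i-1}$ belong to $\mathcal P_{lD}$. Hence $\deg a_i\le l^n=4^{n^2}$ for all $i$. As $4^{n^2}<p$, Newton's interpolation formula expresses $a_i$ as a polynomial over $\F_p$ of at most this degree. Finally, $\phi_0(t)$ fixes $0$, so $\phi_n(t)(0)=\sum_ia_i(t)e_i$.
\end{proof}

Part (a) below is analogous to the classical fact that a complex linear Lie algebra without elements of rank one has finite type.

\begin{Thm}\label{finite}
Let $T$ be a basic set.
\begin{enumerate}
\item If $\sg T=V$ and $\rad(T)=0$, then $|G|\le p^{4^n}$.
\item If a linear form $\xi$ does not vanish identically on $T$, then $|T\cap\ker\xi|\le4^{n^2}|T|/p$.
\end{enumerate}
\end{Thm}

\begin{proof}
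We prove both statements by induction on $n$, the case $n=0$ being trivial.

(a) Fix $1\le i\le n$, and let $C_i$ be the centralizer of $\tau_{e_1},\dots,\tau_{e_i}$ in $K_i$. The conjugacy class of $\tau_{e_j}$ lies in $\tau_{e_j}K_{j-1}$, whence
\begin{equation}\label{index}
[K_i:C_i]\le|K_0|\,|K_1|\cdots|K_{i-1}|.
\end{equation}
An element of $C_i$ has the form $u\mapsto u+h(u)$, where $h\colon V\to V_i$ is constant on the cosets of $V_i$. Composition corresponds to addition, so these maps $h$ form a vector space $\mathcal H$. It is translation invariant because $\hat V$ normalizes $C_i$. For $x\in V$ consider the subspace
\[
W_x=\{h(x)-h(0)\mid h\in\mathcal H\}.
\]
If $h\in\mathcal H$, then $\Delta_xh\in\mathcal H$ takes values in $W_x$. By \eqref{diff} we have $x+W_x\subseteq T(x)$.

We claim that for every non-zero subspace $W\le V_i$, the vectors $x$ with $W\not\le W_x$ span $V$. Suppose instead that they lie in $\ker\xi$ for a linear form $\xi\ne0$. Since $W_x=0$ for $x\in V_1$, the form $\xi$ is defined on $V/V_1$, and it does not vanish identically on the spanning set $T$. The fibres of the projection of $T$ onto its image in $V/V_1$ have equal size. Hence (b) for $V/V_1$ gives
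\[
|T\cap\ker\xi|\le\eta|T|,\qquad\text{where }\eta=4^{(n-1)^2}/p<1/n.
\]
Let $\delta(v)$ be the proportion of $x\in T$ with $x+v\notin T$. Clearly $\delta(v+v')\le\delta(v)+\delta(v')$. The number $|T|\delta(v)$ counts the out-neighbours of $v$ in $\cay(V,T)$ which are not out-neighbours of $0$, so $\delta$ is constant on basic sets. For $x\in T\setminus\ker\xi$ we have $x+W\subseteq T$, so $\delta\le\eta$ on $W$.

Fix $0\ne w\in W$ and put $W'=\sg{T(w)}$. By Lemma \ref{schur}, each vector of $W'$ is a sum of at most $n$ vectors taken from the sets $tT(w)=T(tw)$. Thus $\delta\le n\eta<1$ on $W'$. The kernel of $G$ on $V/W'$ is a non-trivial normal subgroup, so it contains a central element $\tau_z$ with $0\neq z\in W'$. Then $T+z$ is an orbit of $G_0$, and it meets $T$ because $\delta(z)<1$. Hence $z\in\rad(T)$. This contradiction proves the claim.

Next we show by induction on $\dim W$ that $\deg h<\dim W$ whenever $h\in\mathcal H$ takes values in a subspace $W\le V_i$. This is clear for $W=0$. If $W\ne0$ and $W\not\le W_x$, then $\Delta_xh$ takes values in the proper subspace $W\cap W_x$ of $W$, so $\deg\Delta_xh<\dim W-1$. By the claim these $x$ span $V$, and the assertion follows.

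Thus $\mathcal H$ consists of maps $V/V_i\to V_i$ of degree less than $i$, and $\dim\mathcal H\le i\binom{n-1}{i-1}$. Put $s_i=\log_p(|K_0|\cdots|K_i|)$. By \eqref{index} we have $s_i\le2s_{i-1}+n\binom{n-1}{i-1}$, so
\[
\log_p|G|\le s_n\le n\sum_{i=1}^n2^{n-i}\binom{n-1}{i-1}=n3^{n-1}\le4^n.
\]

(b) If $\xi$ is non-zero on $\rad(T)$, then $|T\cap\ker\xi|=|T|/p$. Otherwise we pass to the section $\sg T/\rad(T)$ and may assume that (a) applies. A composition series of $G_0$ provides $g_1,\dots,g_k$ such that each element of $G_0$ is uniquely of the form $g_1^{t_1}\cdots g_k^{t_k}$ with $0\le t_j<p$. For $v\in T$, the points $g_1^{t_1}\cdots g_k^{t_k}(v)$ cover $T$ uniformly. By Lemma \ref{poly}, the value of $\xi$ at this point is a non-zero polynomial in $t\in\F_p^k$ of degree at most $4^{n^2}$. The Schwartz--Zippel lemma completes the proof.
\end{proof}

\begin{prop}\label{lines}
Let $f\in\sym(V)$ satisfy $f(0)=0$ and $f\hat Vf^{-1}\le G$. If $x\in V$ and $\lambda\in V^*$ vanishes on $\rad(T(f(x)))$, then $t\mapsto\lambda f(u+tx)$ has degree at most $4^{n^2}$ for every $u\in V$.
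\end{prop}

\begin{proof}
Put $T=T(f(x))$, $v=f(u)$ and $g=\tau_{-v}(f\tau_xf^{-1})\tau_v\in G$. Then $f(u+tx)=v+g^t(0)$. The element $f\tau_uf^{-1}$ maps $(0,f(x))$ to $(f(u),f(u+x))$, so $g(0)\in T$ by \eqref{diff}. Hence $g$ stabilizes the block $\sg T$. Now apply Theorem \ref{finite}(a) and Lemma \ref{poly} to the section $\sg T/\rad(T)$.
\end{proof}

\section{Homogeneous maps and obstructions}\label{sec3}

Let $U$ and $W$ be $\F_p$-spaces. By a \textit{relation} we mean a finite family of pairs $(x_i,\lambda_i)\in U\times W^*$ with $\sum_ix_i\otimes\lambda_i=0$. Given a relation, we say that $h\colon U\to W$ has \textit{order at most $d$} if $\Delta_{x_i}^d(\lambda_ih)=0$ for all $i$. Equivalently, all functions $t\mapsto\lambda_ih(u+tx_i)$ have degree less than $d$. We put
\[
\iota(h)=\sum_i\lambda_ih(x_i).
\]
Note that $\iota$ vanishes on linear maps.

We start with two observations on obstructions. When reducing modulo $p$, we regard $x_i,w_j$ as vectors and $\xi_j,\lambda_i$ as linear forms.

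\begin{lem}\label{carry}
Suppose that two families satisfy \eqref{O1} and \eqref{O2}. Then
\[
h_0(u)=\frac1p\sum_j\sg{\xi_j,u}^pw_j
\]
has integer coefficients and defines a homogeneous map $\F_p^n\to\F_p^n$. This map satisfies $\lambda_i\big(h_0(u+tx_i)-h_0(u)\big)=\lambda_ih_0(tx_i)$ for all $i,u,t$. Condition \eqref{O3} is equivalent to $\iota(h_0)\ne0$.
\end{lem}

\begin{proof}
As polynomials, $\sg{\xi,u}^p\equiv\sum_a\xi_au_a^p\pmod p$, so integrality follows from \eqref{O1}. Homogeneity holds because $t^p=t$. The integer $(a+b)^p-a^p-b^p$ is divisible by $pb$. Take $a=\sg{\xi_j,u}$ and $b=t\sg{\xi_j,x_i}$ and multiply by $\sg{\lambda_i,w_j}$. The result is divisible by $p^2$ by \eqref{O2}, which gives the identity. The last assertion is immediate.
\end{proof}

\begin{lem}\label{short}
If $\nu(p)\le n$, then there is a $p$-obstruction of dimension $n$ with $|I|=|J|=n^2+1$.
\end{lem}

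\begin{proof}
Adding zero coordinates, we get an obstruction of dimension $n$. Replacing each $\lambda_i$ by an integer multiple $c_i\lambda_i$ preserves \eqref{O2}. The sum in \eqref{O3}, divided by $p$ and reduced modulo $p$, becomes a linear function of $(c_i)\in\F_p^I$. This function is non-zero on the space of linear dependencies among the tensors $x_i\otimes\lambda_i$ over $\F_p$, and that space is spanned by vectors with at most $n^2+1$ non-zero entries. So we can achieve $|I|\le n^2+1$. Treat $J$ in the same way, and add zero pairs if necessary.
\end{proof}

The rest of the section is devoted to a converse of Lemma \ref{carry}.

\begin{Thm}\label{linear}
Let $\dim U,\dim W\le n$, let $d\ge2$ and let $p>2n^2(n+1)^{2n}d$. Suppose that for some relation there is a homogeneous map $h\colon U\to W$ of order at most $d$ with $\iota(h)\ne0$. Then $\nu(p)\le n$.
\end{Thm}

\subsection{Modules with relations of rank one}

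Let $S=S(U)=\bigoplus_eS_e(U)$ be the symmetric algebra of $U$, and let $\fm$ be the ideal generated by $U$. Given any finite family $(x_i,\lambda_i)$ in $U\times W^*$ and $d\geq1$, let $R$ be the submodule of $S\otimes W^*$ generated by the elements $x_i^d\otimes\lambda_i$. An element $P\in S\otimes W^*$ can be evaluated at $w\in W$, giving $P(w)\in S$. Put
\[
U_w=\sg{x_i\mid\lambda_i(w)\ne0}.
\]
The first half of the next proof is the approximation argument of Derksen and Sidman \cite{DS}.

\begin{lem}\label{module}
Let $\dim U,\dim W\le n$ and $e>2n^2d$. If $P\in S_e(U)\otimes W^*$ satisfies $P(w)\in S_e(U_w)$ for all $w\in W$, then $P\in R$.
\end{lem}

\begin{proof}
Pairs with $\lambda_i=0$ play no role and are discarded whenever they arise. Let $M=(S\otimes W^*)/R$, and let $H=H(M)$ be the submodule of elements annihilated by a power of $\fm$. The quotient $M/S\lambda_i$ is a module of the same kind, with $W$ replaced by $\ker\lambda_i$. So is $M/zM$ for $0\neq z\in U$, with $U$ replaced by $U/\sg z$.

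Put $a=\dim U$ and $b=\dim W$. We first show by induction on $a+b$ that $H$ vanishes in degrees greater than $(a+b)nd$. For this statement we may extend scalars to an infinite field. It is clear if $a=0$ or $b=0$. If the $x_i$ do not span $U$, then a vector outside their span is a non-zero-divisor on $M$, and $H=0$. So assume that they span $U$, and put $k=(a+b-1)nd+1$. By induction $H_k$ maps to zero in each $M/S\lambda_i$, so it is annihilated by each $x_i^d$. Therefore $\fm^{nd}H_k=0$. Since $\fm$ is not an associated prime of $M/H$, there is $0\ne z\in U$ which is a non-zero-divisor on $M/H$. Then $H\cap zM=zH$, so $H/zH$ embeds in $H(M/zM)$. By induction $H_l=zH_{l-1}$ for all $l\ge k$. Thus $H_l=z^{l-k}H_k=0$ for $l\ge k+nd$, as required.

We now prove the lemma by induction on $b$, the case $b=0$ being trivial. All $U_w$ lie in the span of the $x_i$, so we may replace $U$ by this span. The induction hypothesis for $\ker\lambda_i$ gives $P\in R+S\lambda_i$, whence $x_i^dP\in R$ for every $i$. So the image of $P$ in $M$ lies in $H_e=0$.
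\end{proof}

\subsection{Reduction of Theorem \ref{linear} to degree $p$}

The operator $\pi g(u)=-\sum_{t\in\F_p^*}t^{-1}g(tu)$ keeps the monomials of degree congruent to $1$ modulo $p-1$ and kills the others. It is a projection onto the homogeneous maps, and it increases neither degree nor order. In particular, the degree of $h$ is $e=1+j(p-1)$ with $0\le j<n$.

Suppose that $j\ge2$. We show, using only $p\ge n(d+1)$, that $j+\dim W$ can be decreased at the cost of replacing $d$ by $(n+1)d$.

Discard the pairs with $\lambda_i=0$ and restrict $h$ to the span of the remaining $x_i$. If the degree drops we are done. So we may assume that $U$ has a basis $x_1,\dots,x_a$ taken from the relation. Let $u_1,\dots,u_a$ be the corresponding coordinates, and put $D=nd$. For a multi-index $\alpha$ with $|\alpha|=D$ define
\[
h_\alpha=\pi\Big(\frac{u^\alpha}{\alpha!}\,\Delta_{x_1}^{\alpha_1}\cdots\Delta_{x_a}^{\alpha_a}h\Big).
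\]
This map is homogeneous, of degree at most $e$ and of order at most $d+D=(n+1)d$. Some $\alpha_i$ is at least $d$, so $h_\alpha$ takes values in the proper subspace $\ker\lambda_i$ of $W$. Restricting all linear forms to this subspace gives a relation again. Hence we are done if $\iota(h_\alpha)\neq0$ for some $\alpha$.

Suppose that all $\iota(h_\alpha)$ vanish. For a reduced monomial $u^\beta$ we have, modulo terms of lower degree,
\[
\sum_{|\alpha|=D}\frac{u^\alpha}{\alpha!}\,\Delta_{x_1}^{\alpha_1}\cdots\Delta_{x_a}^{\alpha_a}u^\beta\equiv\sum_{|\alpha|=D}\binom{\beta_1}{\alpha_1}\cdots\binom{\beta_a}{\alpha_a}u^\beta=\binom{|\beta|}{D}u^\beta.
\]
Since $D\le p+1-j<p$, the coefficient $\binom eD\equiv\binom{p+1-j}D$ is non-zero modulo $p$. Therefore $h'=h-\binom eD^{-1}\sum_\alpha h_\alpha$ is homogeneous of degree less than $e$. Its order is at most $(n+1)d$, and $\iota(h')=\iota(h)\ne0$. This completes the step.

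After at most $2n$ steps we reach $j\le1$. The order bound never exceeds $(n+1)^{2n}d$, so the hypothesis on $p$ permits every step. Renaming the final order bound, we are left with the case $\deg h\le p$ and $p>2n^2d$.

\subsection{Proof of Theorem \ref{linear} in the case of $\deg h\le p$}

After subtracting a linear map we may assume that $h$ is a form of degree $p$. Let $S$ act on polynomials on $U$ by formal differentiation, $x\in U$ acting as $\partial_x$. For a form $g$ of degree $p$ and $P\in S_p(U)$, denote the constant $P(\partial)g$ by $\hat g(P)$. Looking at monomials in any coordinate system, we see two things.
\begin{enumerate}
\item If $\hat g=0$, then $g$ is a combination of $p$-th powers of the coordinates, so it is linear as a function on $U$.
\item Every $\hat g$ vanishes on all $x^p$, $x\in U$. Conversely, a linear form on $S_p(U)$ with this property equals $\hat g$ for a unique reduced scalar-valued form $g$ of degree $p$.
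\end{enumerate}

The polynomial $\Delta_{x_i}^d\lambda_ih$ has degree at most $p-d<p$ and vanishes as a function, so it is zero. Its component of degree $p-d$ is $\partial_{x_i}^d\lambda_ih$. Hence the linear form $P\otimes\lambda\mapsto\lambda\hat h(P)$ on $S_p(U)\otimes W^*$ vanishes on the degree $p$ part of $R$. By Lemma \ref{module} it factors through the evaluation map to $\bigoplus_{w\in W}S_p(U)/S_p(U_w)$. In other words,
\begin{equation}\label{decomp}
\hat h(P)=\sum_{w\in W}\gamma_w(P)\,w,
\end{equation}
where $\gamma_w$ is a linear form on $S_p(U)$ vanishing on $S_p(U_w)$.

Put $\xi_w(x)=\gamma_w(x^p)$. This is a linear form on $U$ which vanishes on $U_w$, so $\xi_w(x_i)\lambda_i(w)=0$ for all $i$ and $w$. Taking $P=x^p$ in \eqref{decomp} gives $\sum_w\xi_w\otimes w=0$. Choose bases, lift all coordinates to integers and add zero coordinates. Then the families $(x_i,\lambda_i)$ and $(\xi_w,w)$ satisfy \eqref{O1} and \eqref{O2}. Let $h_0\colon U\to W$ be the corresponding form from Lemma \ref{carry}. Differentiating over $\Z$ and using $(p-1)!\equiv-1\pmod p$, we find
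\begin{equation}\label{hat0}
\hat h_0(P)=-\sum_wP(\xi_w)\,w,
\end{equation}
where $P$ is viewed as a polynomial function on $U^*$.

The linear form $P\mapsto\gamma_w(P)-P(\xi_w)$ vanishes on all $x^p$ and on $S_p(U_w)$. Apply (b) in a basis of $U$ extending a basis of $U_w$. It shows that this linear form is $\hat g_w$, where no monomial of $g_w$ involves only the coordinates of $U_w$. Thus $g_w$ vanishes on $U_w$, and $\iota(g_ww)=\sum_ig_w(x_i)\lambda_i(w)=0$.

By \eqref{decomp}, \eqref{hat0} and (a), the function $h+h_0-\sum_wg_ww$ is linear. Therefore $\iota(h_0)=-\iota(h)\ne0$, and \eqref{O3} holds by Lemma \ref{carry}. \qed

\section{Proof of the criterion}\label{sec4}

Throughout this section $p>64^{n^2}$.

\subsection{Proof of Theorem \ref{criterion} in the case of $\nu(p)>n$}

Let $\cay(V,\fS')$ and $\cay(V,\fS)$ be isomorphic, and choose $f$ and $G$ as in Proposition \ref{homog}. Let $\Omega$ be the set of pairs $(x,\lambda)\in V\times V^*$ such that $\lambda$ vanishes on $\rad(T(f(x)))$. By Proposition \ref{lines}, $f$ has order at most $d=4^{n^2}+1$ with respect to every relation made of pairs from $\Omega$. Since
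\[
2n^2(n+1)^{2n}d\le4n^2\cdot16^{n^2}\le64^{n^2}<p,
\]
Theorem \ref{linear} gives $\iota(f)=0$ for each such relation.

The set $\Omega$ is closed under multiplying $\lambda$ by scalars, so every linear dependency among its tensors $x\otimes\lambda$ is a relation of this kind. It follows that the assignment $x\otimes\lambda\mapsto\lambda f(x)$, $(x,\lambda)\in\Omega$, extends to a linear form on $V\otimes V^*$. This means that there is a linear map $L\colon V\to V$ with $\lambda(Lx)=\lambda f(x)$ for all $(x,\lambda)\in\Omega$. Thus
\[
Lx\in f(x)+\rad(T(f(x)))\subseteq T(f(x))\qquad(x\in V).
\]
If $x\ne0$, then $0\notin T(f(x))$, so $L$ is invertible. Each set $S_k$ of $\fS$ is a union of basic sets, and $f(S_k')=S_k$. Hence $L(S_k')=S_k$ for all $k$. \qed

\subsection{Proof of Theorem \ref{criterion} in the case of $\nu(p)\le n$}

Isomorphisms of the shape used below, built from polynomials of degree $p$, underlie the examples of Muzychuk, Spiga and Somlai \cite{M03,spiga,S11}.

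Take an obstruction as in Lemma \ref{short} and the map $h_0$ of Lemma \ref{carry}. From here on we work over $\F_p$. Discard the pairs with $x_i=0$. Replacing $(x_i,\lambda_i)$ by $(t_ix_i,t_i^{-1}\lambda_i)$ for suitable scalars $t_i$, we may assume that all vectors $\pm x_i$ are distinct. In $E=V\oplus V$ consider the sets
\[
S_i=\{(x_i,w)\mid\lambda_i(w)=0\},\qquad S_i'=\{(x_i,w)\mid\lambda_i(w)=\lambda_ih_0(x_i)\}.
\]
Append to both lists the $n$ singletons $\{(0,e)\}$, where $e$ runs through a basis of $V$. We obtain tuples $\fS=(S_1,\dots,S_m)$ and $\fS'=(S_1',\dots,S_m')$ with $m\le n^2+n+1$. The $2m$ sets $\pm S_k$ are pairwise disjoint affine subspaces not containing $0$, and so are the sets $\pm S'_k$.

By Lemma \ref{carry}, the map $f(u,w)=(u,w+h_0(u))$ is an isomorphism from $\cay(E,\fS)$ to $\cay(E,\fS')$. A linear map taking $\fS$ to $\fS'$ would fix $0\oplus V$ pointwise, and so have the form $(u,w)\mapsto(Ku,w+Lu)$. Looking at the image of $(x_i,0)$ we would get $\lambda_i(Lx_i)=\lambda_ih_0(x_i)$, and hence $\iota(h_0)=\iota(L)=0$. So there is no such map.

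It remains to remove the colors and the directions; see \cite{MM} for another way of passing from digraphs to graphs. Put $D_k=\{0,1,\dots,k\}\cup\{k+2\}\subseteq\F_p$, and define
\[
\Sigma=(\{0\}\times\F_p^*)\cup\bigcup_{k=1}^m\big((S_k\times D_k)\cup-(S_k\times D_k)\big)\subseteq E\oplus\F_p.
\]
Define $\Sigma'$ from $\fS'$ in the same way. Both sets are closed under negation, and $f\times\mathrm{id}$ is an isomorphism between their Cayley graphs.

Suppose that a linear automorphism $\varphi$ takes $\Sigma$ to $\Sigma'$. A line through the origin other than $0\oplus\F_p$ contains at most $2m<p-1$ points of $\Sigma'$. Hence $\varphi$ fixes the line $0\oplus\F_p$, and $\varphi(v,t)=(\bar\varphi v,bt+\mu(v))$ for a scalar $b$ and a linear form $\mu$. If $v\in S_k$, then $\varphi$ maps the fibre $D_k$ of $\Sigma$ over $v$ onto the fibre of $\Sigma'$ over $\bar\varphi v$. Comparing sizes, we see that $\bar\varphi v\in\pm S_k'$ and that $bD_k$ is a translate of $\pm D_k$, with the same sign.

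The squared differences of $D_1=\{0,1,3\}$ have sum $14\ne0$, so $b^2=1$. Replacing $\varphi$ by $-\varphi$ if necessary, we have $b=1$. In the cyclic order of $\F_p$, the longest run of $D_k$ is followed by a gap of length one, whereas that of $-D_k$ is followed by a gap of length $p-k-3>1$. So the sign is always positive, and $\bar\varphi$ takes $\fS$ to $\fS'$, a contradiction. Thus $E\oplus\F_p\cong\Z_p^{2n+1}$ is not a CI-group. \qed

\section{Proof of the main result}\label{sec5}

By Theorem \ref{criterion}, we have to estimate $\nu(p)$ from both sides.

\subsection{Obstructions of dimension $O((\log p)^{1/3})$}

A \textit{lift} of an integer matrix $M$ is an integer matrix $M'\equiv M\pmod p$ in which every minor divisible by $p$ is divisible by $p^2$.

\begin{prop}\label{lift}
If some matrix $M$ with at most $n$ rows and at most $n$ columns has no lift, then $\nu(p)\le n$.
\end{prop}

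\begin{proof}
Adding zero rows and columns, we assume that $M$ is $n\times n$. Let $M_j$, $j\in J$, be the square submatrices with determinant divisible by $p$, and let $A_j$ and $B_j$ be their sets of rows and columns. By the Smith normal form, $M_j=P\operatorname{diag}(d_1,\dots,d_k)Q$ with $P,Q\in SL_k(\Z)$ and $p\mid d_k$. Put $\xi_j=d_1\cdots d_{k-1}(P^{-1})^{\top}e_k$ and $w_j=Q^{-1}e_k$, where $e_k$ is the last standard basis vector. Then $\xi_j^\top M_j\equiv0$ and $M_jw_j\equiv0\pmod p$. Expanding $\det(P^{-1}(M_j+pE)Q^{-1})$ along the last row gives
\[
\det(M_j+pE)\equiv\xi_j^\top(M_j+pE)w_j\pmod{p^2}
\]
for every integer $k\times k$ matrix $E$. Regard $\xi_j$ and $w_j$ as vectors of $\Z^n$ supported on $A_j$ and $B_j$.

Since $M$ has no lift, the linear system $\xi_j^\top Ew_j\equiv-\xi_j^\top Mw_j/p\pmod p$, $j\in J$, in an unknown $n\times n$ matrix $E$ is inconsistent. Hence, after multiplying the $w_j$ by suitable integers,
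\[
\sum_j\xi_j\otimes w_j\equiv0\pmod p,\qquad\sum_j\xi_j^\top Mw_j\not\equiv0\pmod{p^2}.
\]
As the family $(x_i,\lambda_i)$ take the $2n$ pairs $(e_a,M^\top e_a)$ and $(Me_b,-e_b)$, where $1\le a,b\le n$. Their tensors add up to $M-M=0$, so \eqref{O1} holds. For these two kinds of pairs, the terms of \eqref{O3} are
\[
(\xi_j)_a^p\,(Mw_j)_a\qquad\text{and}\qquad-(\xi_j^\top M)_b^p\,(w_j)_b.
\]
We have $(\xi_j)_a=0$ for $a\notin A_j$, and $p\mid(Mw_j)_a$ for $a\in A_j$. Likewise $(w_j)_b=0$ for $b\notin B_j$, and $p\mid(\xi_j^\top M)_b$ for $b\in B_j$. This proves \eqref{O2}. It also shows that modulo $p^2$ the first term is $(\xi_j)_a(Mw_j)_a$ and the second is zero. So the sum in \eqref{O3} is congruent to $\sum_j\xi_j^\top Mw_j$.
\end{proof}

We now encode arithmetic by vanishing minors, in the manner of von Staudt. The related question of how large a characteristic a small matroid can force is studied in \cite{BFKM}. The exponent three arises because a matrix of size $O(m)$ has room for $m^2$ digits, and a single minor can pin down a digit of $m$ bits. This was suggested by Nelson's bound $2^{n^3/4}$ on the number of representable matroids with $n$ elements \cite{nelson}.

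\begin{prop}\label{upper}
If $m\ge2$ and $p<2^{m^3}$, then $\nu(p)\le18m$.
\end{prop}

\begin{proof}
Let $M$ be an integer matrix whose first row and first column consist of ones. Multiplying rows and columns of a lift by integers congruent to $1$ modulo $p$, we can make its first row and column congruent to $1$ modulo $p^2$. Call an entry of $M$ \textit{forced} if every lift normalized in this way agrees with $M$ modulo $p^2$ at that position. We use three rules.
\begin{enumerate}
\item If two entries in the same row or column are equal and one is forced, so is the other. This follows from the $2\times2$ minor they form with the first row or column.
\item All entries $0$ and $1$ are forced. This follows from the $1\times1$ minors and from (a).
\item If a square submatrix has determinant $0$, and all its entries are forced except possibly one whose cofactor is $\pm1$, then that entry is forced too.
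\end{enumerate}
If a submatrix of determinant $\pm p$ consists of forced entries, then $M$ has no lift. We construct such an $M$.

Let $\mathcal E=\{k,km,km^2\mid1\le k\le m\}$, a set of $3m-2$ integers. Write each $e\in\mathcal E\setminus\{1\}$ as $e'+e''$ with $e',e''\in\mathcal E$, and put
\[
P_1=\begin{pmatrix}1&0&1\\0&1&1\\1&1&2\end{pmatrix},\qquad P_e=\begin{pmatrix}1&2^{e''}\\2^{e'}&2^e\end{pmatrix}.
\]
These matrices are singular. Let the indices $a,b,k$ run from $0$ to $m-1$. Expanding $p$ in base $2^m$, write
\[
p=u^\top Zv,\qquad u_a=2^{m^2a},\quad v_b=2^{mb},\quad0\le Z_{ab}<2^m.
\]
Let $\mathbf I$ and $\mathbf J$ be the identity and all-ones matrices of size $m$, let $D_{kb}=2^k$, and put
\[
Q=\begin{pmatrix}Z&\mathbf J&\mathbf I&0\\D&\mathbf I&0&0\\\mathbf I&0&0&v\\0&0&u^\top&0\end{pmatrix}.
\]
Form the block diagonal matrix with blocks $P_e$, $e\in\mathcal E$, and $Q$. Its size is $9m-2$. Mark the off-diagonal entries of the blocks $P_e$ with $e>1$, and also the entries different from $1$ in $u$, in $v$ and in the first column of $D$. Fewer than $9m$ entries are marked, and each equals $2^e$ for some $e\in\mathcal E$. For each marked entry $2^e$ add a row which has $2^e$ in the column of that entry and in the last column of $P_e$, and zeros elsewhere. Finally, add a first row and a first column of ones. The resulting matrix $M$ has at most $18m$ rows and at most $18m$ columns.

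If the last entry of $P_e$ is forced, then so is every marked entry $2^e$, by three applications of (a) through the added row. Induction on $e$, using (b) and (c), now shows that all blocks $P_e$ are forced. Hence so are $u$, $v$ and the first column of $D$, and by (a) all of $D$. Write $Z_{ab}=\sum_{k\in B}2^k$. The first two block rows and columns of $Q$ contain the singular submatrix
\[
\begin{pmatrix}Z_{ab}&1\ \cdots\ 1\\(2^k)_{k\in B}&\mathbf I_{|B|}\end{pmatrix},
\]
so $Z_{ab}$ is forced by (c). Thus all of $Q$ is forced. Delete its second block row and column. Since
\[
\begin{pmatrix}Z&\mathbf I\\\mathbf I&0\end{pmatrix}^{-1}=\begin{pmatrix}0&\mathbf I\\\mathbf I&-Z\end{pmatrix},
\]
the remaining submatrix has determinant $\pm u^\top Zv=\pm p$. So $M$ has no lift, and Proposition \ref{lift} applies.
\end{proof}

\begin{remark}\label{mersenne}
Let $p=2^q-1$ be a Mersenne prime. In the construction above, omit $Q$ and take for $\mathcal E$ an addition chain of length $O(\log q)$ ending in $q$. The forced entry $2^q$ forms a minor $p$ with the first row and column. Hence $\nu(p)$ and $r(p)$ are $O(\log\log p)$.
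\end{remark}

\subsection{The primes having an obstruction of given dimension}

We need some results from effective elimination theory. For an integer polynomial $g$, let $\hgt(g)$ be the logarithm of the largest absolute value of a coefficient, and let $\|g\|$ be the sum of the absolute values of the coefficients. For an affine variety $\Gamma$ defined over $\Q$, let $\widehat\hgt(\Gamma)\geq0$ be the canonical height of its projective closure \cite{DKS}.

\begin{Thm}[\cite{heintz,DKS}]\label{elim}
Let $f_1,\dots,f_l\in\Z[z_1,\dots,z_k]$ be non-constant polynomials of degree at most $d$ with coefficients $0,\pm1$, and let $\mathcal X\subseteq\C^k$ be their zero set.
\begin{enumerate}
\item The set $\mathcal X$ has at most $d^k$ irreducible components. A component $\Gamma$ defined over $\Q$ satisfies $\deg\Gamma\le d^l$ and $\widehat\hgt(\Gamma)\le ld^l\max_i\log\|f_i\|$.
\item If a non-constant $g\in\Z[z]$ vanishes on $\mathcal X$, then $\alpha g^\mu\in(f_1,\dots,f_l)\Z[z]$ for some $\mu\geq1$ and some integer $\alpha\neq0$ with
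\[
\log|\alpha|\le d^{k+1}\Big(3\hgt(g)+2\deg(g)\big((6k+17)\log(k+4)+3(k+1)\log l\big)\Big).
\]
\item If $f_1$ has no zero on an irreducible variety $\Gamma\subseteq\C^k$ defined over $\Q$, then $\alpha=gf_1$ on $\Gamma$ for some $g\in\Z[z]$ and some integer $\alpha\ne0$ with
\[
\log|\alpha|\le d\big(\widehat\hgt(\Gamma)+(4k+8)\log(k+3)\deg\Gamma\big).
\]
\end{enumerate}
\end{Thm}

Part (a) is obtained by iterating the B\'ezout inequality \cite{heintz} and its arithmetic version \cite[Theorem 0.3]{DKS}. Parts (b) and (c) are special cases of Theorems 0.2 and 0.1 of D'Andrea, Krick and Sombra \cite{DKS}.

\begin{prop}\label{count}
The product of all primes $p$ with $\nu(p)\le n$ is at most $\exp(2^{O(n^3)})$.
\end{prop}

\begin{proof}
Let $N=n^2+1$ and $I=J=\{1,\dots,N\}$. Regard the $s=4nN$ coordinates of the vectors $x_i,\lambda_i,\xi_j,w_j$ as variables $z$, and put $X_{ij}=\sg{\xi_j,x_i}$ and $Y_{ij}=\sg{\lambda_i,w_j}$. We construct a non-zero integer whose absolute value has logarithm at most $2^{O(s)}$, and which is divisible by all the primes in question.

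\textit{Step 1: a short list of zero patterns.} Say that a point has \textit{pattern} $Z\subseteq I\times J$ if $Y_{ij}=0$ for $(i,j)\in Z$ and $X_{ij}=0$ for $(i,j)\notin Z$. Let $\mathcal X\subseteq\C^s$ be the zero set of all products $X_{ij}Y_{ij}$. On an irreducible component of $\mathcal X$, one factor of each product vanishes identically. By Theorem \ref{elim}(a) there is a list $\mathcal Z$ of at most $4^s$ patterns such that every point of $\mathcal X$ has one of them. With $2N$ new variables $a_i,b_j$, put
\[
L_Z=\sum_{(i,j)\in Z}a_ib_jY_{ij}+\sum_{(i,j)\notin Z}a_ib_jX_{ij},\qquad g=\prod_{Z\in\mathcal Z}L_Z.
\]
Then $g$ vanishes on $\mathcal X\times\C^{2N}$, and $\deg g\le4^{s+1}$, $\hgt(g)\le4^s\log(nN^2)$. By Theorem \ref{elim}(b), the ideal generated by the $X_{ij}Y_{ij}$ in $\Z[z,a,b]$ contains $\alpha g^\mu$, where $\alpha\neq0$ and $\log|\alpha|\le2^{O(s)}$.

Suppose that $p\nmid\alpha$ and that $z\in\Z^s$ satisfies \eqref{O2}. Then $g(z,a,b)$ is zero in $\F_p[a,b]$, and so is one of its factors. Hence $z$ modulo $p$ has a pattern from $\mathcal Z$.

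\textit{Step 2: one integer for each pattern.} For a non-empty $Z\in\mathcal Z$ consider the quartic form and the set
\[
\Phi_Z=\sum_{(i,j)\in Z}X_{ij}Y_{ij},\qquad\Gamma_Z=\{(z,v)\in\C^{2s}\mid\Phi_Z(z)\ne0,\ \nabla\Phi_Z(z)=\Phi_Z(z)v\}.
\]
We claim that $\Gamma_Z$ is Zariski closed; this is a form of the {\L}ojasiewicz gradient inequality. Otherwise its closure contains a point with $\Phi_Z=0$, and an irreducible curve through this point meeting $\Gamma_Z$. Parametrize a branch of the curve at this point by power series $(z(t),v(t))$. The series $\phi(t)=\Phi_Z(z(t))$ is non-zero, vanishes at $t=0$, and satisfies $\phi'=\phi\cdot\sg{v,z'}$. This is impossible, because $\phi'$ vanishes to smaller order than $\phi$.

Being a graph over an open subset of $\C^s$, the variety $\Gamma_Z$ is irreducible, and it is defined over $\Q$. It is open in the zero set of the $s$ polynomials $\partial\Phi_Z/\partial z_k-v_k\Phi_Z$, so it is a component of that set. These polynomials have degree $5$, coefficients $0,\pm1$ and at most $2n^2N^2$ terms. By Theorem \ref{elim}(a) and (c) there are $g_Z\in\Z[z,v]$ and an integer $\alpha_Z\ne0$ with
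\begin{equation}\label{unit}
\alpha_Z=g_Z\Phi_Z\ \text{ on }\Gamma_Z,\qquad\log|\alpha_Z|\le2^{O(s)}.
\end{equation}

\textit{Step 3: divisibility.} Let $\nu(p)\le n$ and $p\nmid\alpha$. By Lemma \ref{short} there is a $p$-obstruction $z\in\Z^s$, and by Step 1 it has a pattern $Z\in\mathcal Z$ modulo $p$. At this point
\[
\Phi_Z\equiv\sum_{(i,j)\in Z}X_{ij}^pY_{ij}\equiv\sum_{i,j}X_{ij}^pY_{ij}\pmod{p^2}.
\]
By \eqref{O3}, the integer $\Phi_Z(z)$ is divisible by $p$ exactly once. In particular, $Z$ is non-empty.

On the other hand, $\nabla\Phi_Z(z)\equiv0\pmod p$. Indeed, every term of a derivative with respect to $x_i$ or $\xi_j$ contains a factor $Y_{ij}$ with $(i,j)\in Z$. The gradient with respect to $\lambda_i$ is
\[
\sum_{j:\,(i,j)\in Z}X_{ij}w_j\equiv\sum_{j\in J}\sg{\xi_j,x_i}w_j\equiv0\pmod p
\]
by \eqref{O1}, and the gradient with respect to $w_j$ is treated in the same way.

Thus $v=\nabla\Phi_Z(z)/\Phi_Z(z)$ is a rational vector with denominators prime to $p$. Evaluating \eqref{unit} at $(z,v)\in\Gamma_Z$ gives $p\mid\alpha_Z$. So every prime with $\nu(p)\le n$ divides $\alpha\prod_Z\alpha_Z$. This product has at most $4^s+1$ factors, and $s=O(n^3)$.
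\end{proof}

\subsection{Proof of Theorem \ref{main}}

Proposition \ref{upper} gives $\nu(p)\le18\lceil(\log_2p)^{1/3}\rceil$ for odd $p$. Hence $p>64^{\nu(p)^2}$ for all large $p$, and Theorem \ref{criterion} yields \eqref{factor2}. Since subgroups of CI-groups are CI-groups, it also shows that for large $p$ the group $\Z_p^n$ is not a CI-group whenever
\[
n>36\lceil(\log_2p)^{1/3}\rceil.
\]
The finitely many remaining primes are covered by \cite{nowitz,S11,MM}. This proves (a). By Chebyshev's estimate for the number of primes, it also shows that $\Z_p^n$ fails to be a CI-group for at least $2^{\Omega(n^3)}$ primes.

Let $\mathcal B_n$ be the set of primes for which $\Z_p^n$ is not a \CI-group. By Theorem \ref{criterion}(a), each $p\in\mathcal B_n$ satisfies $p\le64^{n^2}$ or $\nu(p)\le n$. By Proposition \ref{count} there is an absolute constant $C_1$ such that
\begin{equation}\label{final}
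|\mathcal B_n|\le\sum_{p\in\mathcal B_n}\log_2p\le2^{C_1n^3}\qquad(n\geq1).
\end{equation}
This completes the estimate $2^{\Theta(n^3)}$.

For (b), put $y=(\varepsilon\log_2x/C_1)^{1/3}$. If $y<1$, then $r(p)\geq1>y$ for all $p$. Otherwise \eqref{final} with $n=\lfloor y\rfloor$ shows that $r(p)\ge n\ge y/2$ for all but at most $x^\varepsilon$ primes. For (c), note that $p\in\mathcal B_{r(p)+1}$, so \eqref{final} gives $\log_2\log_2p\le C_1(r(p)+1)^3\le8C_1r(p)^3$.

The negative statements were proved for undirected graphs and the positive ones for colored digraphs. Hence they apply to each of the properties CI, DCI and \CI. \qed

\end{document}
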